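```latex
\documentclass[10pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ret}{ret}

\begin{document}

\title[Random Translations and Density of Mixing]
{Random Translations and the Density of Mixing among $C^1$ Symplectomorphisms}
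\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Mixing, ergodicity, symplectic diffeomorphisms, random perturbations}

\begin{abstract}
We show that every $C^1$ symplectomorphism of a closed connected manifold becomes
mixing, almost surely, when it is composed with small random translations at all scales.
Hence $C^1$-generic symplectomorphisms are weakly mixing, with no hyperbolicity
assumption. This extends a theorem of Avila--Bochi--Wilkinson and answers one of their
questions. The same conclusions hold for volume-preserving diffeomorphisms, where they
strengthen a recent theorem of Tang--Li, and in some topologies finer than $C^1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Abundance of Mixing}

Let $M$ be a closed connected $C^\infty$ manifold of dimension $d\ge 2$, carrying either
a symplectic form $\omega$ or just a smooth volume. In both cases $m$ denotes the
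normalized volume. We write $\cD$ for $\Diff^1_\omega(M)$ in the first case and for
$\Diff^1_m(M)$ in the second, with the $C^1$ topology.

A map $g\in\cD$ is \emph{mixing} if
$\int \varphi\cdot\psi\circ g^n\,dm\to\int\varphi\,dm\int\psi\,dm$ for all
$\varphi,\psi\in L^2(m)$. It is \emph{weakly mixing} if the operator
$\psi\mapsto\psi\circ g$ has no nonconstant eigenfunction. Mixing implies weak mixing,
which implies ergodicity.

\begin{thm}\label{t.main}
The mixing diffeomorphisms are dense in $\cD$, and the weakly mixing ones form a dense
$G_\delta$ subset of $\cD$. In particular, on every closed connected symplectic manifold
the $C^1$-generic symplectomorphism is ergodic.
\end{thm}

The problem goes back to Oxtoby and Ulam \cite{OU}, who proved generic ergodicity for
volume-preserving homeomorphisms. For diffeomorphisms, the closest earlier results are
these:
\begin{itemize}
\item Avila, Bochi and Wilkinson \cite{ABW} proved that ergodicity is generic in the open
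subset of $\Diff^1_\omega(M)$ formed by the partially hyperbolic maps. Their Question~2
asks whether it is generic in all of $\Diff^1_\omega(M)$ and $\Diff^1_m(M)$.

\item Avila, Crovisier and Wilkinson showed that a generic map either has all Lyapunov
exponents equal to zero almost everywhere or is ergodic, both in $\Diff^1_m(M)$
\cite{ACW1} and in $\Diff^1_\omega(M)$ \cite{ACW2}. For $\Diff^1_m(M)$,
J.~Rodriguez Hertz \cite{RH} has announced the Bernoulli property in the second
alternative. Her paper also describes recent announcements on the Kolmogorov property of
smooth partially hyperbolic maps.

\item Tang and Li \cite{TL} proved that ergodicity is generic in $\Diff^1_m(M)$. This
settles the volume-preserving half of the question in \cite{ABW}, and the symplectic
half for surfaces.
\end{itemize}
Theorem~\ref{t.main} settles the symplectic half in every dimension. In both settings it
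also goes beyond ergodicity, including where generic maps have zero entropy.

\subsection{Random Translations}

In Section~\ref{s.random} we construct a random element $h$ of $\cD$, as close to the
identity as we wish. It is an infinite composition of independent maps, each of which
translates a small ball by a random vector and is supported in a comparable ball.
Theorem~\ref{t.main} comes from the following statement.

\begin{thm}\label{t.random}
Let $f$ be a bi-Lipschitz homeomorphism of $M$ preserving $m$. Let $\tilde h$ be an
independent copy of $h$, and put $g=\tilde h\circ f\circ h$. For any bounded measurable
functions $\varphi$ and $\psi$, almost surely
$$
\int\varphi\cdot\psi\circ g^n\,dm-\int\varphi\,dm\int\psi\,dm=O(n^{-1/25}).
$$
In particular, $g$ is almost surely mixing.
\end{thm}

The general scheme of the proof is due to Tang and Li \cite{TL}. They perturb
independently in balls of many dyadic sizes, and obtain a Markov chain by refreshing one
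scale at every step. The chain imitates a true orbit until the first close return. They
bound early returns directly, and late returns through an $L^2$ estimate coming from the
motion of pairs of points. Our Proposition~\ref{p.spread} is a version of these
estimates. Controlling returns by perturbing at isolated points of an orbit is also a
theme of Kaloshin and Hunt \cite{KH}.

We depart from \cite{TL} in three ways. First, their local maps have random linear parts
in $\mathrm{SL}(d,\R)$, which drive nearby points apart. We use only translations, which
are Hamiltonian, and separate points by an inequality of Hardy type
(Lemma~\ref{l.hardy}). Second, they control time averages of the chain, with a separate
argument for surfaces. We prove that the chain mixes (Proposition~\ref{p.mix}), by a
finite rank argument that is the same for all $d\ge2$. This is the main new step. It is
inspired by the local modification and counting argument of Burton and Keane \cite{BK}
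in percolation. Third, a single perturbation with infinitely many scales serves for all
times at once. No result of the papers cited so far is assumed in our proofs.

\subsection{Outline of the Proof of Theorem~\ref{t.random}}

To study $g^n$, choose a scale $v$ of order $n^{-2}$, and let $P$ be the Markov operator
obtained by refreshing the translations of that scale in $\tilde h$.

After a time $v^{-o(1)}$, the translations in $h$ have spread this noise so well that
the corresponding power of $P$ has Hilbert--Schmidt norm $v^{-o(1)}$. One consequence is
that $v$-close returns before time $n$ are rare, so $g^n$ and $P^n$ have nearly the same
correlations. Another is that a slightly higher power of $P$ is very close to an
operator of rank $v^{-o(1)}$.

Suppose now that some barrier prevents the chain from mixing. At an intermediate scale
$r$, a small power of $v$, the barrier crosses about $r^{1-d}$ balls or more. Choosing
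anew the translation in one of them typically opens a leak. For the modified chain, the
leak yields a function that lies near a space of dimension $v^{-o(1)}$ and has a
substantial part of its mass in that ball. For any given chain, only $v^{-o(1)}$ balls
can have this property. Since the modified chain has the same law as the original one,
barriers are unlikely.

\subsection{Further Applications}

For $\beta>0$ and $0<t\le1$ let $\varpi_\beta(t)=\exp(-|\log t|^\beta)$. As $t\to0$ this
is smaller than every power of $1/|\log t|$. Embed $M$ in a Euclidean space, so that
derivatives become matrix-valued functions on $M$. Let $\cD^\beta$ be the set of
$f\in\cD$ whose derivative has modulus of continuity $o(\varpi_\beta)$, with the distance
$$
d_{C^1}(f,g)+\sup_{0<\dist(x,y)\le1}
\frac{\|(Df-Dg)(x)-(Df-Dg)(y)\|}{\varpi_\beta(\dist(x,y))}.
$$
Small closed balls of $\cD$ and of $\cD^\beta$ are complete, so these are Baire spaces.

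\begin{thm}\label{t.finer}
The first sentence of Theorem~\ref{t.main} remains true with $\cD$ replaced by
$\cD^\beta$, for any $0<\beta<1/2$. In the symplectic case it also remains true with
$\cD$ replaced by the $C^1$ closure of the group of smooth Hamiltonian diffeomorphisms.
\end{thm}

\subsection{Questions}

The residual set in Theorem~\ref{t.main} cannot be made open and dense, since stably
ergodic symplectomorphisms are partially hyperbolic \cite{HT}. KAM theory rules out
generic ergodicity in high regularity. Our arguments leave two natural improvements
undecided.

\begin{question}
Is mixing generic in $\cD$, rather than only dense?
\end{question}

\begin{question}
Is ergodicity generic in the $C^{1+\alpha}$ topology for small $\alpha>0$?
\end{question}

The restriction $\beta<1/2$ in Theorem~\ref{t.finer} comes from Lemma~\ref{l.return}.

\subsection{Organization of the Paper}

Section~\ref{s.random} defines the perturbation and the Markov chain, and states two
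propositions about the chain. Section~\ref{s.main} deduces the three theorems from them.
The propositions are proved in Sections~\ref{s.spread} and~\ref{s.mix}.

\section{Random Translations and the Associated Chain}\label{s.random}

\subsection{Construction}

Fix a Riemannian metric with volume $m$. In the symplectic case we rescale $\omega$ and
take the metric compatible with it. Every point has local coordinates in which $m$ is
Lebesgue measure and $\omega$, if present, is standard. Take a finite atlas of this kind
and compose its charts with affine maps. We obtain $\rho_0>0$, smaller than the
injectivity radius, and for each $p\in M$ such coordinates $u$ on $B(p,\rho_0)$, centered
at $p$, which distort distances by a factor at most $2$. These charts and their inverses
have uniformly bounded derivatives up to order three.

Let $j_0\ge10$ be a large integer with $s_0:=2^{-j_0}\le\rho_0/1000$. For $j\ge j_0$ put
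$$
\delta_j=\exp\big(-\sqrt j/\log j\big).
$$
This sequence is decreasing and summable. Until \S\ref{ss.chain}, the letters $C$ and $c$
denote positive constants independent of $j_0$.

For each $j\ge j_0$ fix a maximal $2^{-j}$-separated subset of $M$. Each of its points
defines a \emph{cell} $a$, with center $p_a$, scale $s_a=2^{-j}$ and amplitude
$\delta_a=\delta_j$. Put
$$
D_a=B(p_a,4s_a),\qquad B_a=\overline B(p_a,50s_a).
$$
We say that $x$ \emph{meets} $a$ if $x\in B_a$. Order the cells of each scale. The
\emph{cell of $x$ at scale $s$} is the first cell of that scale whose center is within
$s$ of $x$. A ball of radius $500s$ contains at most $C$ centers of scale $s$.

Each cell has a \emph{parameter} $\xi_a\in\R^d$, uniformly distributed in the ball of
radius $\delta_as_a$ about $0$. The parameters are independent. Fix a smooth function
$\zeta$ on $\R^d$, equal to $1$ on $\{|u|\le15\}$ and compactly supported in
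$\{|u|<20\}$. In the coordinates centered at $p_a$, cut off the constant vector field
$\xi_a$ as follows. In the symplectic case, multiply its linear Hamiltonian by
$\zeta(u/s_a)$. In the volume case, its contraction with $du_1\wedge\dots\wedge du_d$ has
a primitive whose coefficients are bilinear in $(\xi_a,u)$, and we multiply this
primitive by $\zeta(u/s_a)$.

Let $h_a\in\cD$ be the time-one map of the resulting field. It is smooth, it is supported
in $B(p_a,40s_a)$, and it is the identity if $\xi_a=0$. In coordinates,
\begin{equation}\label{e.local}
h_a(u)=u+\xi_a\ \text{ for }|u|\le14s_a,\qquad
\|D^i(h_a-\mathrm{id})\|\le C\delta_as_a^{1-i}\ \text{ for }i=0,1,2.
\end{equation}
Let $H_j$ be the composition of the $h_a$ of scale $2^{-j}$, in the chosen order, and set
$$
h=\lim_{J\to\infty}H_{j_0}\circ H_{j_0+1}\circ\dots\circ H_J .
$$
Thus smaller scales act first. For a cell $a$ we write $h=h_a^+\circ h_a\circ h_a^-$,
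where $h_a^\pm$ do not depend on $\xi_a$.

\subsection{Elementary Properties}

\begin{lemma}\label{l.basic}
If $j_0$ is large, the following hold for all values of the parameters.
\begin{enumerate}
\item The limit $h$ exists in $\cD$, is $2$-bi-Lipschitz, and is
$C\sum_{j\ge j_0}\delta_j$-close to the identity. Its derivative has modulus of continuity
$C\sqrt t+C\sum_{j\ge j_0,\ 2^j\ge t^{-1/2}}\delta_j$.
\item If the parameters of scale larger than $s$ vanish, then $h$ moves points by at most
$s/2$.
\item If $x$ does not meet $a$, then $h(x)$ does not depend on $\xi_a$.
\item If $\dist(x,p_a)\le s_a$ and only $\xi_a$ is random, then the law of $h(x)$ has
density at most $C(\delta_as_a)^{-d}$ with respect to $m$.
\end{enumerate}
\end{lemma}

Omitting factors amounts to setting parameters equal to zero, so the lemma also applies
to partial products such as $h_a^\pm$.

\begin{proof}
Follow a point through the factors of $H_j$, and let $s=2^{-j}$. While it stays within
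$s$ of its initial position, at most $C$ factors can act on it. These move it by a total
of at most $C\delta_js<s/4$, so it does stay that close. Summing over the scales gives
(2). We also see that, in charts, $DH_j$ is $C\delta_j$-close to the identity and
$C2^j$-Lipschitz. Hence all finite partial products are $2$-bi-Lipschitz, and
$H_{j}\circ\dots\circ H_J$ converges uniformly as $J\to\infty$ for each $j$.

In a chart around $x$, the derivative of $H_{j_0}\circ\dots\circ H_J$ is the product of
the matrices $DH_j(H_{j+1}\circ\dots\circ H_J(x))$. Each of them converges uniformly as
$J\to\infty$, and $\sum\delta_j<\infty$, so the product converges uniformly. The limit
has modulus of continuity $C\sum_j\min(\delta_j,2^jt)$. This gives (1).

By (2), $h_a^-$ moves points by at most $s_a/2$. So if $x\notin B_a$, then $h_a^-(x)$ is
outside the support of $h_a$, which gives (3). In (4), the point $h_a^-(x)$ lies where
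$h_a$ is the translation by $\xi_a$, and $h_a^+$ preserves $m$.
\end{proof}

For $q\in\{1,2\}$, a real function $\Psi$ and a set $D$, let
$$
\osc_q(\Psi,D)=\inf_{\gamma\in\R}\int_D|\Psi-\gamma|^q\,dm .
$$
The next lemma says that a function which is insensitive to $\xi_a$ is almost constant
near $p_a$.

\begin{lemma}\label{l.poincare}
Fix all the parameters and a cell $a$. Let $h'$ and $h''$ be obtained from $h$ by
replacing $\xi_a$ with two independent samples. Then for every $\Psi\in L^q(m)$,
$$
\osc_q(\Psi\circ h,D_a)\le C\delta_a^{-q}\,\E\,\|\Psi\circ h'-\Psi\circ h''\|_q^q .
$$
\end{lemma}

\begin{proof}
Write $s=s_a$ and $\Psi_1=\Psi\circ h_a^+$, and work in the coordinates at $p_a$. Let
$Q=\{|u|\le10s\}$, and let $I$ be the integral of $|\Psi_1(z)-\Psi_1(z')|^q$ over the
pairs $(z,z')\in Q^2$ with $|z-z'|\le\delta_as$.

The map $h_a\circ h_a^-$ preserves $m$ and sends $D_a$ into $Q$. Therefore
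$$
\osc_q(\Psi\circ h,D_a)\le\osc_q(\Psi_1,Q)
\le Cs^{-d}\iint_{Q^2}|\Psi_1(z)-\Psi_1(z')|^q\,dz\,dz'.
$$
Divide the segment $[z,z']$ into $n=\lceil20/\delta_a\rceil$ equal parts
$[z_i,z_{i+1}]$. The linear map $(z,z')\mapsto(z_i,z_{i+1})$ has determinant $n^{-d}$, so
the double integral is at most $n^{q+d}I$.

On the other hand, by \eqref{e.local},
$$
\E\,\|\Psi\circ h'-\Psi\circ h''\|_q^q
\ge\int_{|u|\le11s}\E\,|\Psi_1(u+\xi_a')-\Psi_1(u+\xi_a'')|^q\,du
\ge c(\delta_as)^{-d}I .
$$
For the last inequality, note that if $|z-z'|\le\delta_as$, then every $u$ within
$\delta_as/2$ of the midpoint is within $\delta_as$ of both $z$ and $z'$. The two
estimates together prove the lemma.
\end{proof}

\subsection{The Markov Chain}\label{ss.chain}

Fix $j_0$ as in Lemma~\ref{l.basic}, and let $f$ and $g=\tilde h\circ f\circ h$ be as in
Theorem~\ref{t.random}. From now on constants may depend on $j_0$ and $f$. Let $\ell$ be
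a sufficiently large multiple of $20d$, and put
$$
v=2^{-\ell},\qquad r=v^{1/(20d)},\qquad \delta=\delta_{3\ell},\qquad
T=\lceil\delta^{-3}\rceil .
$$
The letter $L$ denotes any quantity of the form $\exp(C\ell/\log^2\ell)$, and may change
from line to line. Thus $L=v^{-o(1)}$, and $L$ absorbs fixed powers of $\ell$,
$\delta^{-1}$ and $T$. Note also that $\delta^{-1}$ grows faster than any power of $\ell$.

\emph{Freeze} the parameters of $\tilde h$ of all scales other than $v$, and the
parameters of $h$ of scales smaller than $v^3$. All estimates will be uniform in the
frozen parameters. Let $\xi$ be the finite family of remaining parameters of $h$. In
Sections~\ref{s.spread} and~\ref{s.mix}, ``cell'' means one of the corresponding cells.
Their amplitudes are at least $\delta$.

Write $\tilde h=\tilde h^+\circ\tilde H_\ell\circ\tilde h^-$, where $\tilde H_\ell$ is
the part of scale $v$. Then
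$$
g=\theta\circ F,\qquad\text{where}\quad
\theta=\tilde h^+\circ\tilde H_\ell\circ(\tilde h^+)^{-1},\quad
F=f_0\circ h,\quad f_0=\tilde h^+\circ\tilde h^-\circ f .
$$
The map $f_0$ is frozen, $F$ depends only on $\xi$, and $\theta$ is independent of $\xi$.
All these maps preserve $m$. Let $\Lambda\ge1$, independent of $\ell$, be a bi-Lipschitz
constant for all possible values of $F$ and of $\theta\circ F$. Lemma~\ref{l.basic} gives:
\begin{itemize}
\item[(N1)] $\theta$ moves points by at most $v$, and the identity is a possible value of
$\theta$;
\item[(N2)] the law of $\theta(x)$ has a density $K(x,\cdot)\le C(\delta v)^{-d}$;
\item[(N3)] $\theta(x)$ depends only on a set of parameters determined by $x$, and these
sets are disjoint for points more than $200v$ apart.
\end{itemize}

Let $\theta_0,\theta_1,\dots$ be independent copies of $\theta$, let $X_0$ have law $m$,
and take all of these independent of each other and of $\xi$. Define
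$X_{t+1}=\theta_t(F(X_t))$. Given $\xi$, this is a stationary Markov chain with
transition operator
$$
P=U_FK,\qquad\text{where}\quad U_F\psi=\psi\circ F,\quad
K\psi(x)=\int K(x,y)\psi(y)\,dm(y).
$$
The operators $K$, $P$ and their adjoints are Markov operators preserving $m$, and so
they are contractions of every $L^q(m)$. We write $\PP$ and $\E$ for probability and
expectation over everything that is not frozen, and $\PP_\xi$ and $\E_\xi$ when $\xi$ is
given. The Hilbert--Schmidt norm on $L^2(m)$ is denoted $\|\cdot\|_\HS$.

\begin{prop}\label{p.spread}
We have $\E\,\|P^{T+1}\|_\HS^2\le L$. Moreover, for all $n\ge1$ and $\rho\ge v$,
$$
\PP[\dist(X_0,X_n)\le\rho]\le L\rho^d .
$$
\end{prop}

\begin{prop}\label{p.mix}
There is a function $Z=Z(\xi)$ with $\E Z\le Lr^{d-1}$ such that $\|P^n\psi\|_1\le Z$
whenever $n\ge v^{-1/4}$, $|\psi|\le1$ and $\int\psi\,dm=0$.
\end{prop}

\section{Proofs of Theorems~\ref{t.main}, \ref{t.random} and~\ref{t.finer}}\label{s.main}

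\subsection{From the Chain to the Map}

\begin{proof}[Proof of Theorem~\ref{t.random}]
We may assume that $\varphi$ and $\psi$ are real, that $|\varphi|,|\psi|\le1$, and that
$\int\psi\,dm=0$. Fix $\ell$ as in \S\ref{ss.chain}, and put
$$
N=v^{-1/2},\qquad \Gamma_n=\int\varphi\cdot\psi\circ g^n\,dm,\qquad
\bar\Gamma_n=\int\varphi\cdot P^n\psi\,dm .
$$
Given $\xi$, let $(X_t)$ and $(Y_t)$ be independent copies of the stationary chain. Let
$p(\xi)$ be the probability that two of the $2N$ points $F(X_t)$, $F(Y_t)$, $0\le t<N$,
are within $200v$ of each other. For two points of the same chain we use
Proposition~\ref{p.spread} with $\rho=200\Lambda v$. Two points of different chains are
independent with law $m$. Hence
$$
\E\,p\le LN^2v^d\le Lv .
$$

Now let $x$ and $y$ be independent points with law $m$. Compute $N$ iterates of $x$ under
$g=\theta\circ F$, and then $N$ iterates of $y$, revealing the parameters of $\theta$
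only as they are needed. Suppose $\theta$ is to be evaluated at a point $z$ more than
$200v$ away from all points where it was evaluated before. By (N3) none of the relevant
parameters has been revealed, so $\theta(z)$ has conditional law $K(z,\cdot)$. The two
orbits can thus be coupled with the two chains so that they agree up to time $N$ outside
an event of probability $p(\xi)$.

Since $\Gamma_n^2$ is the mean of $\varphi(x)\psi(g^nx)\varphi(y)\psi(g^ny)$ over
$(x,y)$, we get for $n\le N$
$$
|\E_\xi\Gamma_n-\bar\Gamma_n|\le2p,\qquad
|\E_\xi\Gamma_n^2-\bar\Gamma_n^2|\le2p .
$$
So $\E_\xi(\Gamma_n-\bar\Gamma_n)^2\le6p$. Summing over $n$,
$$
\E\max_{n\le N}(\Gamma_n-\bar\Gamma_n)^2\le Lv^{1/2}.
$$

Let $I_\ell$ be the set of integers in $(2^{-10d}N,N]$. For $n\in I_\ell$,
Proposition~\ref{p.mix} gives $|\bar\Gamma_n|\le Z$. As $r^{d-1}\le v^{1/40}$, we obtain
$$
\E\max_{n\in I_\ell}|\Gamma_n|\le Lv^{1/40}.
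$$
This bound is uniform in the frozen parameters, so it holds after integrating over them
too. Therefore $\sum_\ell2^{\ell/50}\max_{n\in I_\ell}|\Gamma_n|$ is almost surely
finite, the sum being over large multiples of $20d$. The sets $I_\ell$ cover all large
integers, and $n^{1/25}\le2^{\ell/50}$ on $I_\ell$. This proves the asserted decay.

Applying it to all pairs from a countable family of bounded functions dense in $L^2(m)$,
we conclude that $g$ is almost surely mixing.
\end{proof}

\subsection{Density and the $G_\delta$ Argument}

\begin{proof}[Proof of Theorems~\ref{t.main} and~\ref{t.finer}]
Let $f\in\cD$. By Lemma~\ref{l.basic}, $g=\tilde h\circ f\circ h$ belongs to $\cD$ and
tends to $f$ as $j_0\to\infty$, uniformly in the parameters. By Theorem~\ref{t.random},
mixing is dense in $\cD$. In the symplectic case $h$ and $\tilde h$ are $C^1$ limits of
smooth Hamiltonian diffeomorphisms, so $g$ is such a limit whenever $f$ is.

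Suppose that $f\in\cD^\beta$ with $\beta<1/2$. For $\beta<\beta'<1/2$ and large $J$ we
have $\sum_{j\ge J}\delta_j\le\exp(-J^{\beta'})$. So the modulus in
Lemma~\ref{l.basic}(1) is $o(\varpi_\beta)$, uniformly in $j_0$. Also
$\varpi_\beta(Ct)=O(\varpi_\beta(t))$. By the chain rule, the derivatives of all the maps
$g$ have a common modulus of continuity that is $o(\varpi_\beta)$. Together with $C^1$
convergence, this gives $g\to f$ in $\cD^\beta$. Thus mixing is dense in each of the
spaces considered.

It remains to see that weak mixing is a $G_\delta$ condition, which is an argument of
Halmos \cite{Ha}. Let $(\varphi_i)$ be continuous functions forming a dense subset of the
space $L^2_0(m)$ of functions with zero mean. Let $\cO_j$ be the set of $g$ for which
there is $n\ge1$ with
$$
\Big|\int\varphi_i\cdot\varphi_{i'}\circ g^n\,dm\Big|<1/j\qquad\text{for all }i,i'\le j.
$$
This set is open in each of our topologies. If $g\in\bigcap_j\cO_j$, then a sequence of
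powers of $\psi\mapsto\psi\circ g$ tends weakly to zero on $L^2_0(m)$, which excludes
nonconstant eigenfunctions. Conversely, the correlations of a weakly mixing map tend to
zero along a set of times of density one, so such a map lies in every $\cO_j$.
\end{proof}

\section{Proof of Proposition~\ref{p.spread}}\label{s.spread}

In \S\ref{ss.return} and \S\ref{ss.pairs}, $(\theta_t)$ is an arbitrary \emph{fixed}
sequence of possible values of $\theta$, and the estimates are uniform in this sequence.
The \emph{orbit} of $x_0$ is defined by $x_{t+1}=\theta_t(F(x_t))$. We take $x_0$ with
law $m$, independent of $\xi$. Since every step preserves $m$, each $x_t$ also has law
$m$ and is independent of $\xi$.

We shall often use the following consequence of Lemma~\ref{l.basic}(3). If none of
$x_i,\dots,x_{t-1}$ meets $a$, then changing $\xi_a$ while keeping $x_i$ fixed does not
change $x_i,\dots,x_t$.

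\subsection{Early Returns}\label{ss.return}

\begin{lemma}\label{l.return}
If $1\le n\le\delta^{-4}$ and $\rho\ge v$, then
$\PP[\dist(x_0,x_n)\le\rho]\le L\rho^d$.
\end{lemma}

\begin{proof}
Let $c_n$ be the supremum of $\rho^{-d}\,\PP[\dist(x_0,x_j)\le\rho]$ over $1\le j\le n$,
$\rho\ge v$ and all sequences $(\theta_t)$. Put $c_0=0$. We shall prove that
\begin{equation}\label{e.recursion}
c_n\le C\delta^{-d}\big(1+\ell\,n\,c_{\lfloor n/2\rfloor}\big).
\end{equation}
For $n\le\delta^{-4}$ this gives $1+c_n\le\delta^{-d-5}(1+c_{\lfloor n/2\rfloor})$. Hence
$$
c_n\le\delta^{-(d+5)(1+\log_2n)}\le\exp\big(C\log^2(1/\delta)\big)\le L,
$$
as required.

The right side of \eqref{e.recursion} increases with $n$, so it suffices to estimate the
probability of $\cE=\{\dist(x_0,x_n)\le\rho\}$. At the cost of a constant we may assume
that $\rho$ is dyadic and $\rho\le s_0$. Let
$$
\Delta=\min_{0<j<n}\dist(x_j,x_n),
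$$
with $\Delta=\infty$ if $n=1$. For dyadic $s\in[\rho,s_0]$, let $\cH_s$ be the event that
one of the following holds:
\begin{align*}
\dist(x_j,x_n)&\le200s &&\text{for some $j$ with } n/2\le j<n,\\
\dist(x_1,x_{j+1})&\le203\Lambda s &&\text{for some $j$ with } 1\le j<n/2 .
\end{align*}
These are returns after at most $\lfloor n/2\rfloor$ steps, so
$\PP(\cH_s)\le Cn\,c_{\lfloor n/2\rfloor}s^d$. Moreover
\begin{equation}\label{e.halving}
\cE\cap\{\Delta<200s\}\subset\cH_s .
\end{equation}
Indeed, if $\Delta$ is attained at some $j<n/2$, then $\dist(x_0,x_j)\le201s$, and by
(N1) one more step gives $\dist(x_1,x_{j+1})\le201\Lambda s+2v$.

Now regard $x_1,\dots,x_n$ as functions of the independent variables $x_1$ and $\xi$. The
event $\cE$ is contained in
$$
\cE'=\{\dist(F(x_n),x_1)\le2\Lambda\rho\}.
$$
Consider the event that $\Delta\ge100s$ and that the cell of $x_n$ at scale $s$ is a
given cell $a$. On this event none of $x_1,\dots,x_{n-1}$ meets $a$. So changing $\xi_a$
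preserves the event, the points $x_1,\dots,x_n$, and membership in $\cH_s$. Integrate over
$\xi_a$ first, using Lemma~\ref{l.basic}(4), and then sum over $a$. We get
\begin{align*}
\PP\big(\cE'\cap\{\Delta\ge100s\}\cap\cH_s\big)
&\le C\Big(\frac{\rho}{\delta s}\Big)^d\PP(\cH_s)
\le C\delta^{-d}n\,c_{\lfloor n/2\rfloor}\,\rho^d,\\
\PP\big(\cE'\cap\{\Delta\ge100s_0\}\big)&\le C\delta^{-d}\rho^d .
\end{align*}

Finally, either $\Delta<200\rho$, or $\Delta\ge100s_0$, or $100s\le\Delta<200s$ for one
of at most $\ell$ dyadic numbers $s\in(\rho,s_0]$. In the first case we use
\eqref{e.halving} with $s=\rho$. In the others we use \eqref{e.halving} and the last two
bounds. Adding up proves \eqref{e.recursion}.
\end{proof}

\subsection{Separation of Pairs}\label{ss.pairs}

For $o\in M$ and $R\le s_0$, let $W(o,R)$ be the set of cells $b$ with
$$
s_b\le R\qquad\text{and}\qquad 50s_b<\dist(p_b,o)\le500s_b .
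$$
There are at most $C\ell$ of them, and $o$ meets none. The following is a crude form of
Hardy's inequality.

\begin{lemma}\label{l.hardy}
If $\Psi\in L^2(m)$ vanishes outside $\{v^2/\Lambda\le\dist(\cdot,o)\le R\}$, then
$$
\|\Psi\|_2^2\le C\ell^3\sum_{b\in W(o,R)}\osc_2(\Psi,D_b).
$$
\end{lemma}

\begin{proof}
Denote the sum by $S$. For $z$ with $v^2/\Lambda\le\dist(z,o)\le3R$, let $s(z)$ be the
dyadic number with $100s(z)\le\dist(z,o)<200s(z)$. Then $v^3\le s(z)\le R$, and the cell
$b$ of $z$ at scale $s(z)$ belongs to $W(o,R)$. Write $D(z)=D_b$.

Given $z_0$ in the annulus of the statement, move away from $o$ along the geodesic
through $z_0$. Mark points $z_1,z_2,\dots$ with
$\dist(z_{i+1},o)=\frac{201}{200}\dist(z_i,o)$, and stop at the first one whose distance
to $o$ is at least $2R$. There are at most $C\ell$ steps, and $\Psi$ vanishes on the last
ball $D(z_i)$.

The scales $s(z_i)$ do not decrease, and $D(z_i)\cap D(z_{i+1})$ contains
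$B(z_{i+1},s(z_i))$. So this intersection has measure at least $c\,m(D(z_0))$. The means
of $\Psi$ over consecutive balls therefore differ by at most $C(S/m(D(z_0)))^{1/2}$.
Hence $\int_{D(z_0)}\Psi^2\,dm\le C\ell^2S$. The annulus is covered by at most $C\ell$
such balls.
\end{proof}

\begin{lemma}\label{l.pairs}
Let $x_0$ and $y_0$ have law $m$ and be independent of each other and of $\xi$. Then
their orbits satisfy
$$
\PP\big[\dist(x_0,y_0)\le2v\ \text{ and }\ \dist(x_T,y_T)\le2v\big]\le Lv^{2d}.
$$
\end{lemma}

\begin{proof}
Let $\cE$ be this event. Put $\gap(x)=\min_{0\le i<j\le T}\dist(x_i,x_j)$, and define
$\gap(y)$ likewise. By Lemma~\ref{l.return},
\begin{equation}\label{e.gap}
\PP[\gap(x)\le\rho]\le L\rho^d\qquad\text{for }\rho\ge v.
\end{equation}
Let $\kappa=10^4\Lambda$. We make three reductions. By symmetry, it suffices to treat the
part of $\cE$ where $\gap(x)\le\gap(y)$. By \eqref{e.gap}, the part where
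$\gap(x)<2\kappa v$ has probability at most $Lv^d\cdot Cv^d$. Since $(x_t,y_t)$ has law
$m\times m$, the part where $\dist(x_t,y_t)<v^2$ for some $t\le T$ has probability at
most $C(T+1)v^{2d}$.

Let $s_1$ be the largest dyadic number with $\kappa s_1\le s_0$. For dyadic
$s\in[2v,s_1)$ let $\cG_s=\{\kappa s\le\gap(x)<2\kappa s\}$, and let
$\cG_{s_1}=\{\gap(x)\ge\kappa s_1\}$. In all cases $\PP(\cG_s)\le Ls^d$. There are at
most $\ell$ values of $s$, so we fix one and bound what is left of $\cE\cap\cG_s$. We
split it into two cases.

\medskip\noindent
\emph{Case 1: $\dist(x_t,y_t)>s$ for some $t\le T$.}
Fix $x_0$ and $y_0$ with $\dist(x_0,y_0)\le2v$. The first such time $t$ satisfies
$0<t<T$ and $s<\dist(x_t,y_t)\le\Lambda s$. Let $\cE_{t,b}$ be the event that $\cG_s$
holds, that $t$ is the first such time, and that $b$ is the cell of $y_t$ at scale
$s/128$.

On $\cE_{t,b}$ the point $x_t$ does not meet $b$. Because $\gap(x)\ge\kappa s$, neither
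do the other points $x_i$, nor $y_0,\dots,y_{t-1}$. So changing $\xi_b$ preserves
$\cE_{t,b}$ and the points $x_T$ and $y_t$.

If moreover $\gap(y)\ge\gap(x)$, then $y_{t+1},\dots,y_{T}$ do not meet $b$ either. In
that case $y_T=G(h(y_t))$, where $G$ is $\theta_t\circ f_0$ followed by the remaining
steps computed with $\xi_b=0$. The map $G$ preserves $m$ and does not depend on $\xi_b$.
By Lemma~\ref{l.basic}(4), the probability over $\xi_b$ that $G(h(y_t))$ is within $2v$
of $x_T$ is at most $C(v/\delta s)^d$.

The events $\cE_{t,b}$ are disjoint subsets of $\cG_s$. Sum over $t$ and $b$, integrate
over $y_0\in\overline B(x_0,2v)$, and then over $x_0$. Case~1 contributes at most
$$
C\Big(\frac{v}{\delta s}\Big)^dv^d\,\PP(\cG_s)\le Lv^{2d}.
$$

\medskip\noindent
\emph{Case 2: $y_t\in\Omega_t:=\{v^2\le\dist(\cdot,x_t)\le s\}$ for all $t\le T$.}
Fix $x_0$, and reveal successively the parameters of the cells met by
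$x_0,\dots,x_{T-1}$. This determines $x_0,\dots,x_T$. The other parameters remain
independent, with their original laws. Assume that $\cG_s$ holds, and let
$W_t=W(x_t,\Lambda s)$ for $0\le t<T$.

Since $\gap(x)\ge\kappa s$, the families $W_t$ are disjoint, and for $i\ne t$ no point
within $s$ of $x_i$ meets a cell of $W_t$. In particular no parameter of
$\bigcup_tW_t$ has been revealed. Condition on all parameters outside $\bigcup_tW_t$. For
the rest of the proof, $\E$ is the resulting conditional expectation.

Let $G_t$ be the map $\theta_t\circ F$ with the parameters of $\bigcup_{i\ne t}W_i$ set
equal to zero. The maps $G_t$ are independent. Each $G_t$ agrees with $\theta_t\circ F$
on $\Omega_t$ and sends $x_t$ to $x_{t+1}$. Extending functions by zero, define
$$
A_t\colon L^2(\Omega_{t+1})\to L^2(\Omega_t),\qquad
A_t\Phi=1_{\Omega_t}\,\E[\Phi\circ G_t].
$$
The conditional probability of Case~2 is at most
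$$
\int A_0A_1\cdots A_{T-1}1_{\Omega_T}\,dm\le\prod_{t<T}\|A_t\| .
$$

Let $\Phi\in L^2(\Omega_{t+1})$, and put
$$
V=\E\,\big\|\Phi\circ G_t-\E[\Phi\circ G_t]\big\|_2^2
=\|\Phi\|_2^2-\big\|\E[\Phi\circ G_t]\big\|_2^2\le\|\Phi\|_2^2-\|A_t\Phi\|_2^2 .
$$
For $b\in W_t$, replacing $\xi_b$ by a new sample does not change the law of $G_t$. So
Lemma~\ref{l.poincare} and the triangle inequality give
$\E\osc_2(\Phi\circ G_t,D_b)\le C\delta^{-2}V$. The function $\Phi\circ G_t$ satisfies the
hypothesis of Lemma~\ref{l.hardy} with $o=x_t$ and $R=\Lambda s$. Hence
$$
\|\Phi\|_2^2=\E\,\|\Phi\circ G_t\|_2^2\le C\ell^4\delta^{-2}V .
$$
It follows that $\|A_t\|^2\le1-c\delta^2\ell^{-4}$. As $T\ge\delta^{-3}$, Case~2
contributes at most $\exp(-c\delta^{-1}\ell^{-4})\le v^{2d}$.
\end{proof}

\subsection{The Hilbert--Schmidt Norm}

\begin{proof}[Proof of Proposition~\ref{p.spread}]
We have $P^{T+1}=U_FK(P^{T-1}U_F)K$. The operator $P^{T-1}U_F$ is the average, over the
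noise, of the operators $U_G$ with
$$
G=F\circ\theta_{T-2}\circ F\circ\dots\circ\theta_0\circ F .
$$
This is a composition of $T$ steps, the last of which has $\theta_{T-1}=\mathrm{id}$. By
convexity, $\|P^{T+1}\|_\HS^2$ is at most the average of
$$
\|KU_GK\|_\HS^2=\iint(K^*K)(x,y)\,(KK^*)(Gx,Gy)\,dm(x)\,dm(y).
$$
By (N1) and (N2), the kernels of $K^*K$ and $KK^*$ are bounded by $C(\delta v)^{-d}$ and
vanish at pairs more than $2v$ apart. Lemma~\ref{l.pairs} gives
$$
\E\,\|P^{T+1}\|_\HS^2\le C(\delta v)^{-2d}\,Lv^{2d}\le L .
$$

For $n\le2T+2$, the second assertion follows by averaging Lemma~\ref{l.return} over the
noise. For larger $n$, let $Q$ be the operator with kernel $1_{\dist(x,y)\le\rho}$. Its
norm on $L^2(m)$ is at most $C\rho^d$, so
$$
\PP_\xi[\dist(X_0,X_n)\le\rho]=\tr\big(P^{T+1}P^{n-2T-2}P^{T+1}Q\big)
\le C\rho^d\,\|P^{T+1}\|_\HS^2 .
$$
Taking expectations completes the proof.
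\end{proof}

\section{Proof of Proposition~\ref{p.mix}}\label{s.mix}

Put $\tau=\ell(T+1)$, so that $\tau\le L$. In this section $a$ ranges over the cells of
scale $r$. There are at most $Cr^{-d}$ of them, and each point lies in at most $C$ of the
balls $B_a$.

\subsection{Approximation by Finite Rank}

Let $\lambda_a(\xi)$ be the supremum of $\int_{B_a}|\Phi|\,dm$ over all functions
\begin{equation}\label{e.class}
\Phi=P^\tau w-(P^*)^\tau w'\qquad\text{with}\quad |w|,|w'|\le1
\quad\text{and}\quad\|\Phi\|_1<\tau^2r^d .
\end{equation}
The function $\lambda_a$ is lower semicontinuous, hence measurable. The next lemma says
that functions of this form can concentrate on only a few cells.

\begin{lemma}\label{l.rank}
$\sum_a\E\lambda_a\le Lr^d$.
\end{lemma}

\begin{proof}
Fix $\xi$, and let $k=\|P^{T+1}\|_\HS^2$. At most $4k$ singular values of $P^{T+1}$
exceed $1/2$. So $P^{T+1}=R+S$, where $R$ has rank at most $4k$ and $\|S\|\le1/2$. The
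operator
$$
R_1=P^\tau-S^\ell=\sum_{i=0}^{\ell-1}P^{(T+1)i}\,R\,S^{\ell-1-i}
$$
has rank at most $4k\ell$, and $\|P^\tau-R_1\|\le2^{-\ell}=v$. Let $V$ be the sum of the
ranges of $R_1$ and $R_1^*$. Then $\dim V\le8k\ell$, and every $\Phi$ as in
\eqref{e.class} is within $2v$ of $V$ in $L^2$, hence in $L^1$.

Auerbach's lemma states that a finite-dimensional normed space has a basis of unit
vectors in which every coordinate of a vector is bounded b
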